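# On lattice animals in nonamenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a uniformly chosen connected set of $n$ vertices containing the identity in a Cayley graph of a nonamenable group. We encode the part of the set between two of its points as a word, with one letter for each cut vertex between them. For every such group and every finite generating set, we prove that the number of these sets is asymptotic to a constant times $\lambda^nn^{-3/2}$. We also prove that the random set, with distances divided by $\sqrt n$, converges to the Brownian tree in the Gromov–Prokhorov sense.

## 1. Motivation

A *lattice animal* is a finite connected set of vertices of a graph. Animals are a standard model of branched polymers. On a regular tree a random animal is essentially a conditioned branching process, so the number of animals of size $n$ grows like $\lambda^nn^{-3/2}$, and their scaling limit is Aldous's Brownian tree [2]. Our goal is to prove both statements on every nonamenable Cayley graph (Theorem 3.1).

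On $\mathbb Z^d$, tree-like behavior is expected for $d>8$. A diagrammatic criterion for it goes back to [5, 19]. Hara and Slade [8] verified this criterion for lattice trees and bond animals, in sufficiently high dimension or for spread-out models. Exact asymptotics [9] and a scaling limit [6] followed for lattice trees. These proofs use the lace expansion and need a small parameter.

Outside Euclidean space, the closest earlier work is by Madras and Wu [16], who obtained mean-field exponents on regular tessellations of hyperbolic space in dimensions two and three. Benjamini [3, Section 3] raised the problem of random connected sets in nonamenable hyperbolic graphs, with the Brownian tree as the expected limit. Related results for self-avoiding walk are in [10, 14]. For percolation, Hutchcroft [11] showed how to exploit $\ell^2$ bounds on the critical two-point function, and a recent preprint [17] establishes such bounds on all nonamenable quasi-transitive graphs. We prove an analogous bound for animals without using those results.

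Our starting point is the method of Bonner, Thiffeault and Valkó [4], which builds on [18]. They track a path by the word of windows it passes through. The generating function factorizes at the windows, and limit theorems follow from a simple leading eigenvalue of a transfer matrix. A general Cayley graph has no windows, so we use the cut vertices of the animal itself. Distant letters of the resulting word interact, and the main work is to show that this interaction is weak. We do so by a self-improving argument about patterns, loosely related to the pattern theorem of [15].

Sections 2 and 3 give the setup and the result, and Section 4 gives examples. Section 5 deduces the result from three propositions, which are proved in Section 6 and Appendix A.

## 2. Preliminaries

### 2.1. Animals and convolution norms

Let $\Gamma$ be a nonamenable group with identity $e$ and a finite symmetric generating set of size $d$. Write $\operatorname{dist}$ for the left-invariant word metric. Two sets *touch* if their distance is at most $1$. The constants $C,c>0$ and $\theta\in(0,1)$ may change from line to line.

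For $f\ge0$ on $\Gamma$, let $\|f\|$ be the norm of convolution by $f$ on $\ell^2(\Gamma)$. This norm is monotone, submultiplicative and unchanged by $f\mapsto\check f$, where $\check f(x)=f(x^{-1})$. It satisfies $\|f\|_\infty\le\|f\|_2\le\|f\|\le\|f\|_1$. By Kesten's theorem [13], the step distribution $p$ of simple random walk has $\rho:=\|p\|<1$.

Let $a_n$ be the number of animals of size $n$ containing $e$. Put $\lambda=\limsup a_n^{1/n}\in(1,\infty)$, $z_c=1/\lambda$, and $w(A)=z_c^{|A|-1}$. A *pointed animal* is an animal with an ordered pair of marked vertices, up to translation; we usually place the first mark at $e$. For a set $\mathcal A$ of pointed animals define
$$G_{\mathcal A}(y)=\sum_{(A,e,y)\in\mathcal A}w(A),\qquad m(\mathcal A)=\|G_{\mathcal A}\|_1 .$$
Write $G_n$ and $\chi_n$ for these quantities when $\mathcal A$ is the set $\mathcal P_n$ of all pointed animals of size at most $n$. Put $G=\lim G_n$ and $\chi(z)=\sum_k ka_kz^{k-1}$.

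Given three vertices of an animal, cut a spanning tree at their median. This writes the animal as a union of three animals that share only the median. Summing over one of the three vertices gives
$$\sum_{A\ni e,y,\ |A|\le n}|A|\,w(A)\le\chi_n\,(G_n*G_n)(y).\tag{2.1}$$
The same holds with any $z\ge0$ in place of $z_c$.

The next three lemmas are proved in Appendix A. For a random set $X$ put $u_X(x)=P(x\in X)$.

**Lemma 2.1.** *Let $X,Y$ be random sets and $g$ a random element with law $q$, all independent. Then $P(X\text{ touches }gY)/(d+1)$ is at most*

1. $\|u_X\|\,\|q\|\,\|u_Y\|$;
2. $\|q\|_\infty\,E|X|\,E|Y|$;
3. $\|q\|\,E|Y|$, *if $X=x^{-1}T$ with $T$ a random finite set and $x$ uniform in $T$.*

An *assembly* is built as follows. Independently sample pointed animals, called *cores*, from sets $\mathcal A_1,\dots,\mathcal A_r$, with probabilities proportional to their weights. Also sample $q$ simple random walks of length $\ell\ge1$, called *connectors*. Join these *segments* at their ends in a fixed tree pattern, with every core attached to a connector. The *output* is the union, with its unused marks, up to translation.

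**Lemma 2.2.** *Let $\mathcal E$ be an event on which no two cores touch. Suppose that each output has a set of at most $D$ vertices meeting every connector of every assembly in $\mathcal E$ that produces it. Then the outputs obtained on $\mathcal E$ have total weight at least*
$$P(\mathcal E)\,(C^\ell D)^{-q}\prod_i m(\mathcal A_i).$$
*The same holds with $z_c$ replaced by any $z\in[z_c/2,z_c]$.*

**Lemma 2.3.** *There is a $K\ge1$ such that $\sqrt n/12\le\chi_n\le n^K$ for all large $n$.*

### 2.2. Words

A *letter* $s=(B,x)$ is an animal $B\not\ni e$ adjacent to $e$, together with a vertex $x\in B$, such that no third vertex separates $e$ from $x$ in $B\cup\{e\}$. We also allow the *blank* letter $(\emptyset,e)$. Put $|s|=|B|$ and $w_z(s)=z^{|s|}/2$.

Extend $|\cdot|$ additively and $w_z$ multiplicatively to words, and write $w=w_{z_c}$. Let $\operatorname{len}u$ be the number of letters of $u$.

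A word $s_1\cdots s_j$ determines vertices $x_0=e$ and $x_i=x_{i-1}x(s_i)$. Its $i$th letter has *base* $x_{i-1}$ and *body* $B_i=x_{i-1}B(s_i)$. The word is *admissible* if the sets $\{e\},B_1,\dots,B_j$ are disjoint, and every edge between two of them joins a body to its own base. Subwords of admissible words are admissible, and blanks do not affect admissibility.

Cut a pointed animal $(A,e,y)$ at the vertices separating $e$ from $y$. This identifies nonempty admissible words without blanks with pointed animals in which $y\ne e$ and $A\setminus\{e\}$ is connected. Summing over all insertions of blanks gives the weight $2z^{|A|-1}$.

Let $Z_j(z)$ be the total weight of admissible words of length $j$, and put $Z_j=Z_j(z_c)$. On functions of finite admissible words define
$$L_zf(\xi)=\sum_{s:\ s\xi\text{ admissible}}w_z(s)f(s\xi).$$
Let $\delta_u$ be the indicator that a word begins with $u$. Then $Z_j(z)=L_z^j\delta_\emptyset(\emptyset)$.

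### 2.3. Skeletons

Let $e,y_1,\dots,y_k\in A$. These vertices, together with those separating $e$ from some $y_i$, form a tree rooted at $e$, ordered by separation. The configuration is *generic* if the $y_i$ are distinct leaves and no vertex has more than two children. It then has a *shape* $\tau$, a planted binary tree with $k$ labeled leaves and $2k-1$ edges, which we call *arms*.

For a tree vertex $x$, let $C(x)$ be the union of the components of $A\setminus\{x\}$ that contain its children. The *root piece* is $A\setminus C(e)$. Each non-leaf $x$ is the base of a piece with body $C(x)\setminus\bigcup_{x'}C(x')$, where $x'$ runs over its children. This piece is a letter if $x$ has one child. If $x$ has two children we call it a *hub*.

Thus a generic configuration consists of a root piece, $k-1$ hubs, and a possibly empty word on each arm. The only constraint is that no two pieces *conflict*: their bodies must be disjoint, and any edge between them must join a body to its own base.

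Allow blanks, and give a hub with body $B$ the weight $z^{|B|}$. Let $Z_\tau(\mathbf j;z)$ be the total weight of configurations whose words have lengths $\mathbf j=(j_a)$. Each generic marked animal contributes $2^{2k-1}z^{|A|-1}$ to $\sum_{\mathbf j}Z_\tau(\mathbf j;z)$. Put $|\mathbf j|=\sum_aj_a$.

## 3. Statement of main result

The subtree of the Brownian tree spanned by its root and $k$ random points has shape $\tau$ and arm lengths $(t_a)$ with joint density
$$t\,e^{-t^2/2},\qquad t=\sum_at_a;\tag{3.1}$$
see [2, Lemma 21]. Let $\mathbf D_k$ be the matrix of distances between the root and leaves of this subtree.

**Theorem 3.1.** *For every Cayley graph of a finitely generated nonamenable group there are constants $\mathfrak a,\sigma\in(0,\infty)$ with the following properties.*

1. *$a_n\sim\mathfrak a\,\lambda^nn^{-3/2}$ as $n\to\infty$.*
2. *Let $A_n$ be a uniform animal of size $n$ containing $y_0=e$, and let $y_1,y_2,\dots$ be independent uniform points of $A_n$. For every $k$,*
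$$\Big(\frac{\operatorname{dist}(y_i,y_{i'})}{\sigma\sqrt n}\Big)_{0\le i,i'\le k}\longrightarrow\mathbf D_k\quad\text{in law.}$$

**Remark 3.2.** Part 2 is Gromov–Prokhorov convergence in the ambient metric. In this topology it solves Benjamini's problem for Cayley graphs, with no hyperbolicity assumption. We do not prove Gromov–Hausdorff convergence.

## 4. Examples

### 4.1. Regular trees

On the $d$-regular tree, $a_n=\frac{d}{(d-2)n+2}\binom{(d-1)n}{n-1}$. Away from the root, $A_n$ is a conditioned branching process with offspring law $\mathrm{Bin}(d-1,\frac1{d-1})$. Hence
$$\lambda=\frac{(d-1)^{d-1}}{(d-2)^{d-2}},\qquad\mathfrak a=\frac{d\sqrt{d-1}}{\sqrt{2\pi}\,(d-2)^{5/2}},\qquad\sigma^2=\frac{d-1}{d-2}.$$

### 4.2. One-ended groups

The theorem applies to surface groups of genus at least two, to $\mathrm{SL}_3(\mathbb Z)$, and to nonamenable torsion groups. It also applies to $F_2\times\mathbb Z^2$, even when almost all generators lie in $\mathbb Z^2$ and $\rho$ is close to $1$.

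## 5. Outline of proof

The first proposition is where nonamenability enters.

**Proposition 5.1.** *The function $F(y)=\sum_{A\ni e,y}|A|^{2/5}w(A)$ satisfies $\|F\|<\infty$. Moreover, $(z\chi(z))'\ge c\,\chi(z)^3$ for $z\in[z_c/2,z_c)$.*

The second replaces the Perron–Frobenius step of [4]. Throughout, $|z|\le z_c$.

**Proposition 5.2.** *We have $1\le Z_j\le C$ and $\sum_sw(s)\operatorname{dist}(e,x(s))<\infty$. The operators $L_z$ act boundedly, and norm-continuously in $z$, on a Banach space $\mathfrak B$, and the following hold.*

1. *$\sum_{\operatorname{len}u=m}\|\delta_u\|_{\mathfrak B}\le C^m$ and $\sum_{\operatorname{len}u=m}w(u)|f(u)|\le C\|f\|_{\mathfrak B}$.*
2. *Near $z_c$ we have $L_z^j=\Lambda(z)^j\Pi_z+O(\theta^j)$, with $\Lambda$ and $\Pi$ continuous, $|\Lambda|\le1$ and $\Lambda(z_c)=1$. The projection $\Pi_{z_c}f=\nu(f)h$ has rank one. At all other points of the circle $|z|=z_c$, the spectral radius is less than $1$.*
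3. *There is a random integer $S\ge0$ such that $1-\Lambda(z)=E[1-(z/z_c)^S]+O(|z-z_c|^{3/4})$.*
4. *There is a $\beta>0$ such that, for fixed $\varepsilon\in(0,1)$ and $i=\lfloor(1-\varepsilon)j\rfloor$, the admissible words of length $j$ with $|\operatorname{dist}(e,x_i)-\beta i|>\varepsilon j$ have total weight $o(1)$.*

**Proposition 5.3.** *Fix $k$.*

1. *There are $R>0$ and $V\ge0$, independent of $k$ and $\tau$, such that as $z\to z_c$ and all $j_a\to\infty$,*
$$Z_\tau(\mathbf j;z)=RV^{k-1}\Lambda(z)^{|\mathbf j|}+o(1).$$
2. *Choose $J$ consecutive letters of one arm. Insert in the sum $Z_\tau$ any factor of modulus at most $1$ that depends only on the other pieces, each taken up to translation. The result is $O(|\Lambda(z)|^J+\theta^J)$ near $z_c$, and $O(\theta^J)$ on the rest of a thin annulus $z_1\le|z|\le z_c$. Both bounds are uniform in $\mathbf j$ and in the factor.*

*Proof of Theorem 3.1.*

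**The singularity.** For real $z<z_c$ close to $z_c$, the eigenvalue $\Lambda(z)$ is real, and it is less than $1$ because $\sum_jZ_j(z)<\infty$. For $k=1$ every configuration is generic. For $k=2$, a nongeneric configuration is a one-arm configuration in which one of the vertices $x_i$ carries the other mark. Proposition 5.3 and dominated convergence therefore give, as $z\uparrow z_c$,
$$\chi(z)\sim\frac{R}{2(1-\Lambda)},\qquad(z\chi(z))'=\frac{RV+o(1)}{8(1-\Lambda)^3}.$$
By Proposition 5.1, $V>0$. Integrating $z_c\chi'\sim VR^{-2}\chi^3$ gives
$$1-\Lambda(z)\sim b\,(1-z/z_c)^{1/2},\qquad b^2=V/2.\tag{5.1}$$

Proposition 5.2(3) and Karamata's Tauberian theorem now give $P(S>i)\sim b(\pi i)^{-1/2}$. This extends (5.1) to complex $z\to z_c$. Indeed, $1-Eu^S=(1-u)\sum_iP(S>i)u^i$, and by Abel summation the terms with $i>M/|1-u|$ contribute $O(M^{-1/2}|1-u|^{1/2})$. Consequently both bounds in Proposition 5.3(2) are at most
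$$C\exp\big(-cJ\,|1-z/z_c|^{1/2}\big).\tag{5.2}$$

**Counting.** Let $Z_{\tau,n}(\mathbf j)$ be the contribution of animals of size $n$ to $Z_\tau(\mathbf j;z_c)$. Apply Cauchy's formula on $z=z_ce^{-(1+\mathrm iy)/n}$, $|y|\le\pi n$. Using (5.2) for the longest arm gives
$$Z_{\tau,n}(\mathbf j)\le C(1+|\mathbf j|)^{-2}e^{-c|\mathbf j|/\sqrt n}.\tag{5.3}$$
If $j_a/\sqrt n\to t_a>0$ and $t=\sum_at_a$, then $Z_\tau(\mathbf j;z)\to RV^{k-1}e^{-bt\sqrt{1+\mathrm iy}}$. Dominated convergence and Laplace inversion give
$$nZ_{\tau,n}(\mathbf j)\longrightarrow RV^{k-1}\frac{bt}{2\sqrt\pi}\,e^{-b^2t^2/4}.\tag{5.4}$$

Take $k=2$. By (5.3) for one arm, nongeneric configurations have weight $O(\log n)$. Since $t^{-2}e^{-ct}$ is integrable on $\mathbb R_+^3$, we may sum (5.4) to obtain
$$n^2a_nz_c^{n-1}=\frac18\sum_{\mathbf j}Z_{\tau,n}(\mathbf j)+O(\log n)\sim\frac{R\sqrt n}{2b\sqrt\pi}.$$
This proves part 1.

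**The skeleton.** Take general $k$, and insert blanks at random according to their weights. Dividing (5.4) by $2^{2k-1}n^ka_nz_c^{n-1}$ shows that $(\tau,\mathbf j/\sqrt n)$ has limiting density $(b^2/2)^kte^{-b^2t^2/4}$. After scaling lengths by $b/\sqrt2$, this is (3.1). It has total mass one, so the configuration is generic with probability tending to one, and the rescaled skeleton converges in law.

**Distances.** Take $k=1$ and $j\asymp\sqrt n$. Consider an event of total critical weight $W$ that does not depend on some stretch of $\varepsilon j$ letters. By Cauchy's formula and (5.2), its contribution to $nZ_{\tau,n}(j)$ is at most
$$C\int_{\mathbb R}\min\{W,e^{-c\varepsilon|y|^{1/2}}\}\,dy.$$

For the event in Proposition 5.2(4), this tends to zero. The event that the last $\lceil\varepsilon j\rceil$ letters have displacement above $\sqrt\varepsilon j$ has $W\le C\sqrt\varepsilon$ by Markov's inequality. It does not depend on the first half of the word, so its contribution vanishes as $\varepsilon\to0$. Hence $\operatorname{dist}(e,y_1)=\beta j+o(\sqrt n)$ in probability.

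The numbers of blanks between successive nonblank letters are independent with mean one. So $\operatorname{dist}(e,y_1)$ is $2\beta$ times the number of vertices separating $e$ from $y_1$, up to $o(\sqrt n)$. Every $(A_n,y_i,y_{i'})$ with $i\ne i'$ has the same law up to translation, so this holds for every pair.

The number of vertices separating two marks differs by $O(k)$ from the number of nonblank letters between them in the skeleton. Part 2 follows with $\sigma=\sqrt2\,\beta/b$. ∎

## 6. Proofs of the main steps

### 6.1. Proof of Proposition 5.1

A connector of length $C\log n$ keeps two animals of size $n$ apart, but it costs a power of $n$ in weight. We first construct substitutes that cost only $n^{o(1)}$.

Call $\kappa$ *attainable* if, for every large real $N$, there is a set $\mathcal M=\mathcal M_N$ of pointed animals, called *markers*, of size at most $L=N^{o(1)}$, such that
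$$\|G_{\mathcal M}\|\le N^{-1+o(1)}m(\mathcal M),\qquad m(\mathcal M)\ge N^{-\kappa-o(1)}.$$

**Lemma 6.1.** *There is a smallest attainable $\kappa$. It is nonnegative, and the markers can be chosen so that $m(\mathcal M)=N^{-\kappa+o(1)}$.*

*Proof.* Sort the support of $p^{*t}$ by distance from $e$ and by the dyadic size of $p^{*t}$. One of the $O(t^2)$ classes has probability at least $c/t^2$. Take as markers one geodesic to each point of that class. Then $G_{\mathcal M}/m(\mathcal M)\le Ct^2p^{*t}$ and $m(\mathcal M)\ge z_c^t$. Taking $t=\lceil C\log N\rceil$ shows that some $\kappa$ is attainable. Lemma 2.3 gives $m(\mathcal M)\le N^{o(1)}$, so $\kappa\ge0$. The infimum is attained by a diagonal argument.

If $\eta=N^{-\kappa}/m(\mathcal M)<1$, modify the markers with each endpoint $y$ as follows. If one has weight above $\eta G_{\mathcal M}(y)$, keep only that one, and add $O(\log N)$ vertices to it until its weight first falls below this level. Otherwise keep a subset with total weight between $\eta G_{\mathcal M}(y)$ and twice that. The new function is within a constant factor of $\eta G_{\mathcal M}$. ∎

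Fix these markers. Given $\varepsilon\in(0,1/4]$ and $0\le\delta<\varepsilon/(4K)$, put $n=N^\varepsilon$ and choose $\ell$ so that
$$\rho^\ell(L+\ell)^2N^\delta\to0,\qquad\ell=\Big(\frac{\delta}{\log(1/\rho)}+o(1)\Big)\log N.$$

Call $T\in\mathcal P_n$ *split* if it is the end-to-end union of a pointed animal $T_1$, a marker $M$ and a pointed animal $T_2$, with $|T|\ge|T_1|+|M|+|T_2|-2\ell-2$. Let $\mathcal I$ be the set of unsplit elements of $\mathcal P_n$. Then
$$G_n\le G_{\mathcal I}+\lambda^{2\ell}\,G_n*G_{\mathcal M}*G_n.\tag{6.1}$$

**Lemma 6.2.** *Fix $k\ge1$. Along any sequence of $N$ for which $m(\mathcal I)\ge\frac12N^{-\delta}\chi_n$, there are sets $\mathcal M'$ of pointed animals of size $O(n)$ with*
$$m(\mathcal M')\ge m(\mathcal M)^{k+1}m(\mathcal I)^kN^{-C_1\delta k-o(1)},\qquad\frac{\|G_{\mathcal M'}\|}{m(\mathcal M')}\le N^{-k-1+C_1\delta k+o(1)}.$$
*Here $C_1$ depends only on the graph.*

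*Proof.* Assemble $k+1$ markers alternating with $k$ elements of $\mathcal I$, with a connector between successive cores. Let $\mathcal E$ be the event that only consecutive segments touch, and let $\mathcal M'$ be its set of outputs. There are three kinds of pairs to check.

- Two segments with a marker between them touch with probability at most $Cn^2N^{-1+o(1)}$, by Lemma 2.1(2).
- An element of $\mathcal I$ touches a neighboring marker with probability at most $CN^\delta\rho^\ell L$. Indeed, Lemma 2.1(3) applies to a sample from $\mathcal P_n$, whose marks are uniform, and conditioning on $\mathcal I$ costs at most $2N^\delta$.
- For $r=n^{1/(4K)}$, Lemma 2.3 gives $\|G_n\|_\infty\le\chi_r+\chi_n/r\le C\chi_n/r$. By Lemma 2.1(2), the marker and connector before an element of $\mathcal I$ touch those after it with probability at most $CN^\delta(L+\ell)^2/r$.

Thus $P(\mathcal E)\to1$.

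We next bound $D$ in Lemma 2.2. Fix an output $W$ and one assembly in $\mathcal E$ producing it. In a second such assembly, let $Z$ be the union of a marker $M$ and its adjacent connectors. We claim that $Z$ meets a marker or connector of the first assembly.

This is clear for the two end markers. Suppose it fails for another marker, with connectors $\gamma_1,\gamma_2$. Since $Z$ is connected, it lies in a single core $T\in\mathcal I$ of the first assembly.

Write $W=W_1\cup M\cup W_2$, where $W_1$ and $W_2$ are the unions of the earlier and later segments of the second assembly. These two sets do not touch, and $W_i\setminus\gamma_i$ does not touch $M$. The part of the first assembly before $T$ is connected, avoids $M$ and contains the first mark of $W$. It therefore lies in $W_1$. Likewise the part after $T$ lies in $W_2$.

So $T_i=T\cap W_i$ contains the $i$th mark of $T$. It is connected, because a path in $T$ from $T_i$ to $M$ reaches $\gamma_i$ before leaving $W_i$. Finally $T_i\cap M\subset\gamma_i$. Hence $T=T_1\cup M\cup T_2$ is split, a contradiction. This proves the claim.

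Now fix a shortest path within $W$ between its marks. Every connector of the second assembly meets this path. By the claim, it does so within distance $L+2\ell$ in $W$ of a marker or connector of the first assembly. A shortest path has only $O(k(L+\ell))$ such vertices. So $D=N^{o(1)}$, and Lemma 2.2 gives the first inequality.

Since the cores are disjoint, $w(W)$ is at most the product of their weights. Therefore $\|G_{\mathcal M'}\|\le d^{2k\ell}\|G_{\mathcal M}\|^{k+1}m(\mathcal I)^k$, which gives the second inequality. ∎

*Proof of Proposition 5.1.*

**Step 1: $\kappa=0$.** Suppose $\kappa>0$. Take $\delta=0$ and $\varepsilon=\min\{1/4,\kappa/(4K)\}$. The last term of (6.1) has total mass at most $N^{2K\varepsilon-\kappa+o(1)}\to0$. Hence $m(\mathcal I)\ge\chi_n/2\ge cN^{\varepsilon/2}$.

For $k\ge2$ put $N'=N^{k+1}$. Lemma 6.2 gives families of size at most $(N')^{1/k}$, with norm-to-mass ratio at most $(N')^{-1+o(1)}$ and mass at least $(N')^{-\kappa+\varepsilon/4}$. Letting $k$ grow slowly with $N'$ shows that $\kappa-\varepsilon/4$ is attainable. This is a contradiction.

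**Step 2: $\chi_n\le n^{1/2+o(1)}$.** Take $\delta=0$ and $\varepsilon=1/4$. Assemble three legs from a common center, each consisting of a connector, a marker, a connector and an element of $\mathcal P_n$. Regard the three central connectors as mutually consecutive.

With probability tending to one, only consecutive segments touch. The first two estimates in Lemma 6.2 cover all pairs except a marker against the marker or central connector of another leg. Those pairs have probability $O(\rho^\ell(L+\ell)^2)$.

Let $y_1,y_2,y_3$ be the marks of the output $W$, and let $d_W$ be its intrinsic metric. Fix a shortest path between each pair of marks. Let $Z$ be the union of all markers and connectors, a connected set of size at most $r=N^{o(1)}$. Every connector meets one of the three paths, and every path meets $Z$. Hence, for $x\in Z$ and $i\ne i'$,
$$d_W(y_i,x)+d_W(x,y_{i'})=d_W(y_i,y_{i'})+O(r).\tag{6.2}$$
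These equations determine each $d_W(y_i,x)$ up to $O(r)$, so $D=O(r)$.

Lemma 2.2 gives $4n\chi_{4n}\ge\chi_n^3n^{-o(1)}$. The finite number $\gamma=\limsup\log\chi_n/\log n$ therefore satisfies $1+\gamma\ge3\gamma$, so $\gamma\le1/2$.

**Step 3: $\|G_n\|\le n^{1/2-c}$ for large $n$.** Take $\varepsilon=1/(4K)$, $k>4K$, and $\delta>0$ small. If $m(\mathcal I)\ge\frac12N^{-\delta}\chi_n$ for arbitrarily large $N$, Lemma 6.2 gives $\chi_{Cn}\ge n^{k/4}$. This contradicts Lemma 2.3.

The last term of (6.1) has norm at most $\lambda^{2\ell}n^{2K}N^{-1+o(1)}\le1$. Thus $\|G_n\|\le N^{-\delta}\chi_n+1$, and Step 2 applies.

**Step 4: the norm bound.** By (2.1) and Step 2,
$$\|G_{2n}-G_n\|\le n^{-1/2+o(1)}\|G_{2n}\|^2.\tag{6.3}$$
With Step 3 this gives $(1-n^{-c/2})\|G_{2n}\|\le\|G_n\|$ for large $n$, so $\|G\|<\infty$. Multiplying (6.3) by $n^{2/5}$ and summing over dyadic $n$ now gives $\|F\|<\infty$.

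**Step 5: the differential inequality.** Sample three pointed animals of arbitrary size with weights $z^{|A|-1}$, and join each to a common center by a connector. By (2.1), each has $u_A\le G*G$. By Lemma 2.1(1), for a fixed large $\ell$, no two of them touch with probability at least $1/2$.

Equation (6.2) leaves boundedly many choices for the center. Animals with three marks have generating function $(z\chi)'$, so Lemma 2.2 gives $(z\chi)'\ge c\chi^3$. ∎

### 6.2. Proof of Proposition 5.2

The *terminals* of a letter or hub are its base and the children of its base. Write $H$ for its body together with its base. The next two lemmas are proved in Appendix A.

**Lemma 6.3.** *The sum of $|H|^{2/5}w(H)$ over all letters and hubs is finite. For each choice of terminal $t$, the function $x\mapsto\sum|H|^{2/5}w(H)\mathbf 1\{tx\in H\}$ has finite convolution norm. Also $\sum_sw(s)\operatorname{dist}(e,x(s))<\infty$.*

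Let $T_j(y)$ be the weight of admissible words of length $j$ with $x_j=y$. Then $T_{i+j}\le T_i*T_j$ and $\sum_jT_j\le2G$. Hence $(j+1)T_j\le4G*G$, and submultiplicativity gives
$$\|T_j\|\le C\theta^j.\tag{6.4}$$

**Lemma 6.4.** *Given $C_0$ and $\varepsilon>0$, there is a finite set $\mathcal F$ of words with the following properties.*

1. *Let $\xi,\xi'$ be independent admissible random words, with $\xi$ finite. Suppose that for every $u$, both $P(\xi\text{ ends with }u)$ and $P(\xi'\text{ begins with }u)$ are at most $C_0w(u)$. With probability at least $1-\varepsilon$ there are $u,u',r\in\mathcal F$ such that $\xi=\xi_1u$, $\xi'=u'\xi_2$, and $\xi_1r\xi_2$ is admissible.*
2. *Let $\xi$ be an infinite admissible random word in which each $u$ occurs at each position with probability at most $C_0w(u)$. For every $n$, with probability at least $1/2$, a subword $u\in\mathcal F$ starting just after position $n$ can be replaced admissibly by some $u'\in\mathcal F$ with $|u'|=|u|+1$.*

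*Proof of Proposition 5.2.*

**Step 1: bounds on $Z_j$.** The sequence $Z_j$ is submultiplicative, and $\infty=\chi(z_c)\le G(e)\sum_jZ_j$. So $Z_j\ge1$.

For $z\in[z_c/2,z_c)$ and $t\in[1/2,1]$, put $X(t)=\sum_jZ_j(z)t^j$. Apply Lemma 6.4(1), with $C_0=1$, to two words sampled with these weights. A resulting word of length $j$ has $O(j+1)$ preimages, so $X^2\le C(tX)'$. Integrating from $t$ to $1$ gives $X(t)\le C/(1-t)$.

Letting $z\uparrow z_c$ yields $\sum_{i\le j}Z_i\le C(j+1)$. As in [10], some $i\le j$ has both $Z_i$ and $Z_{j-i}$ bounded, so $Z_j\le C$.

**Step 2: the space.** Put $\varphi(s)=w(s)\big(1+\eta(1+|s|)^{2/5}\big)$, and extend $\varphi$ multiplicatively. Let $T_j^\varphi$ and $Z_j^\varphi$ be the sums with $\varphi$ in place of $w$. For fixed $j$, Lemma 6.3 gives $T_j^\varphi\to T_j$ in $\ell^1$ as $\eta\to0$. By submultiplicativity we can fix $\theta<1$ and then $\eta>0$ so that
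$$\|T_j^\varphi\|\le C\theta^j,\qquad Z_j^\varphi\le C\theta^{-j/40}.$$

Every function on finite admissible words is uniquely of the form $f=\sum_uc_u\delta_u$. Define $\mathfrak B$ by the norm $\sum_u|c_u|\varphi(u)$. Part 1 follows from Step 1.

For an admissible word $vv'$ with $\operatorname{len}v=n$ we have
$$L_z^n\delta_{vv'}=w_z(v)\Big(\delta_{v'}-\sum_u\delta_{v'u}\Big).\tag{6.5}$$
Here $u$ runs over words for which $v'u$ is admissible and $vv'u$ first becomes inadmissible at its last letter. This identity is in the spirit of the Goulden–Jackson method [7].

The last letter of such a $u$ touches a given set of $1+|v|$ vertices. By Lemma 6.3,
$$\sum_u\varphi(u)\le C\sum_{j}\min\{\theta^{-j/40},(1+|v|)\theta^j\}\le C(1+|v|)^{1/40}.\tag{6.6}$$
If $M$ is the largest value of $1+|s|$ among the letters of $v$, it follows that
$$\|L_z^n\delta_{vv'}\|_{\mathfrak B}\le Cn(1+\eta)^{-n}M^{-3/8}\|\delta_{vv'}\|_{\mathfrak B}.\tag{6.7}$$

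Take $n=1$, and note that $L_z\delta_\emptyset=\sum_sL_z\delta_s$. We find that $L_z$ is bounded and that
$$\|L_z-L_{z'}\|\le C|z-z'|^{3/8}.\tag{6.8}$$

There are finitely many words of a given length with bounded $M$. So (6.7) with $v'$ empty shows that $L_z^n$ is compact on the closed span of the $\delta_u$ with $\operatorname{len}u<n$. On the closed span of the others, it has norm at most $Cn(1+\eta)^{-n}$. Hence the essential spectral radius of $L_z$ is less than $1$.

For fixed $\xi$, Step 1 gives $|L_z^n\delta_u(\xi)|\le C_\xi w(u)$ for all $n$ and $u$. Thus $L_z^nf(\xi)$ is bounded in $n$ for every $f\in\mathfrak B$. This excludes eigenvalues outside the unit circle and Jordan blocks on it. For $|\zeta|=1$, the Cesàro averages of $\zeta^{-n}L_z^n$ therefore converge to the eigenprojection $\Pi_{z,\zeta}$.

**Step 3: eigenvalues on the unit circle.** Put $\nu(f)=\Pi_{z_c,1}f(\emptyset)$. This functional is positive, and $\nu(\delta_\emptyset)\ge1$. It satisfies $\nu(\delta_u)=\sum_s\nu(\delta_{us})$, because a power of $L_{z_c}$ annihilates the indicator of a single word. So it defines a finite measure on infinite admissible words. By (6.5),
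$$\nu(vE)=w(v)\nu(E)\quad\text{whenever all words of }vE\text{ are admissible}.\tag{6.9}$$
In particular, any $u$ occurs at any given position with measure at most $Cw(u)$.

Fix $|z|=z_c$, $|\zeta|=1$ and a finite word $\xi_0$. For $n\ge\operatorname{len}u$ we have $|L_z^n\delta_u(\xi_0)|\le L_{z_c}^n\delta_u(\emptyset)$. So $f\mapsto\Pi_{z,\zeta}f(\xi_0)$ is given by a measure $g\nu$ with $|g|\le1$. By (6.5), almost everywhere,
$$g(v\xi)=\zeta^{-\operatorname{len}v}(z/z_c)^{|v|}g(\xi).\tag{6.10}$$

Let $\xi$ have law proportional to $\nu$. Suppose that on some event we modify $\xi$ after position $n$, obtaining a word $\tilde\xi$ whose law is at most $C\nu$, with $C$ independent of $n$. Since $g$ is an $L^1$ limit of functions of finitely many letters, $g(\xi)-g(\tilde\xi)\to0$ in $L^1$ on that event. By (6.9), this applies to three modifications.

- Splice a long prefix of $\xi$ to an independent copy $\xi'$, using Lemma 6.4(1). By (6.10), $|g(\tilde\xi)|=|g(\xi')|$. Since $\varepsilon$ is arbitrary, $|g|$ is constant. If $(z,\zeta)=(z_c,1)$, the same argument shows that $g$ itself is constant.
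- Insert a blank. This multiplies $g$ by $\zeta^{-1}$, so $g=0$ unless $\zeta=1$.
- If $\zeta=1$, apply Lemma 6.4(2). This multiplies $g$ by $z/z_c$, so $g=0$ unless $z=z_c$.

Thus $\Pi_{z,\zeta}=0$ unless $(z,\zeta)=(z_c,1)$, and $\Pi_{z_c,1}f=\nu(f)h$ with $h\ge0$ and $\nu(h)=1$. Part 2 follows from (6.8) and the perturbation theory of a simple isolated eigenvalue [12].

The same theory gives $\Lambda(z)=\nu(L_zh)+O(\|L_z-L_{z_c}\|^2)$. This is part 3, with $S$ the size of the first letter under the shift-invariant probability measure $h\nu$. Such expansions are used for stable limit laws in [1].

**Step 4: the speed.** By Kingman's theorem and Lemma 6.3, $\operatorname{dist}(e,x_i)/i$ converges $h\nu$-almost surely. Existence and value of the limit are unaffected by removing a prefix. So the splicing argument shows that the limit exists and equals a constant $\beta$, $\nu$-almost everywhere.

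By (6.4), $\nu(\operatorname{dist}(e,x_i)\le ci)\le Cd^{ci}\theta^i$. Hence $\beta>0$.

Finally, by (6.5) and (6.6), for $\operatorname{len}u=i\le j$,
$$\big|L_{z_c}^j\delta_u(\emptyset)-\nu(\delta_u)\big|\le C\theta^{j-i}w(u)(1+|u|)^{1/40}.$$
The sum over $u$ is $O(j\theta^{j-i})$, by Step 1 and Lemma 6.3. This proves part 4. ∎

### 6.3. Proof of Proposition 5.3

Divide the arms into boundedly many stretches. Call a configuration *relaxed* if each stretch is admissible, with no other constraint. By Lemma 6.3 and the bound $Z_j\le C$, relaxed configurations with given lengths have bounded total weight.

Consider two given pieces with $r$ letters between them. The relaxed configurations in which they conflict have weight $O(\theta^r)$. To see this, apply Lemma 2.1(1) with weights in place of probabilities. The two pieces are controlled by Lemma 6.3, or by $\|G\|$ for the root piece. The stretches between them are controlled by (6.4). Everything else contributes a bounded factor.

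*Proof of part 1.* Fix $m$ and suppose all $j_a\ge2m$. Retain the constraints within each arm. At each hub, and at the root piece, retain the constraints among that piece and the nearest $m$ letters of its arms. Discard all others.

Each discarded pair is separated by some $r\ge m$ letters, and the number of such pairs is polynomial in $r$. So the error is $O(\theta^m)$.

The weight of an arm of length $j$ whose first and last $m$ letters are $u$ and $v$ equals $w_z(v)L_z^{j-m}\delta_u(v)$. By Proposition 5.2(1,2), this is
$$\Lambda(z)^j\,\nu(\delta_u)\,w(v)h(v)+o(1),$$
with the error measured in $\ell^1$ over $(u,v)$. The sum now factorizes over the root, the $k-1$ hubs and the $k$ leaves. Hence
$$Z_\tau(\mathbf j;z)=R_mV_m^{k-1}\Lambda(z)^{|\mathbf j|}+o(1)+O(\theta^m).$$

Taking $z=z_c$ and $k=1$ shows that $R_m$ converges. Its limit is positive because $Z_\tau(j;z_c)\ge Z_j\ge1$. Taking $k=2$ then shows that $V_m$ converges. ∎

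*Proof of part 2.* Keep the factor and the numbers of all other letters fixed, and write $Z(J)$ for the sum. Removing the chosen stretch leaves two parts. For $J\ge2m$, ignore conflicts between these parts. Also ignore conflicts between each part and the stretch, except for the $m$ letters nearest to that part. As above, the error is $O(\theta^m)$, uniformly.

Given the two parts, the sum over the stretch has the form
$$\sum_{\operatorname{len}v=m}w_z(v)f_2(v)\,L_z^{J-m}f_1(v),$$
where $f_1$ and $f_2$ are indicators depending on $m$ letters. Proposition 5.2(1,2) therefore gives, near $z_c$,
$$Z(J)=c_m\Lambda^J+O(C^m\theta^{J-m})+O(\theta^m),$$
where $|c_m|\le C^{m+1}$ and $c_m$ does not depend on $J$.

Choose $K'$ so large that both errors are $O(\theta^m)$ when $J\ge K'm$. Taking $J=K'(m+1)$ gives $|c_{m+1}-c_m|\le C\theta^m|\Lambda|^{-K'(m+1)}$. This is summable for $z$ close to $z_c$, so the $c_m$ are uniformly bounded. Now take $m=\lfloor J/K'\rfloor$.

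On the rest of a thin annulus, compactness gives $\|L_z^J\|\le C\theta^J$. The same computation then applies with $c_m=0$. ∎

## Appendix A. Supplemental proofs

*Proof of Lemma 2.1.* Let $B$ be the unit ball. The expected number of pairs in $X\times gY$ at distance at most one is $\sum_{b\in B}(\check u_X*q*u_Y)(b)$. This gives parts 1 and 2.

For part 3, put $f=q*u_Y*\mathbf 1_B$. Given $T$, the expected number is $|T|^{-1}\sum_{x,y\in T}f(x^{-1}y)\le\|f\|$. ∎

*Proof of Lemma 2.2.* Given the output, there are at most $D(\ell+1)d^\ell$ choices for each connector. There are at most $2^{\ell+1}$ ways to specify which of its vertices lie in cores. These data determine the union of the cores, whose components are the cores themselves.

Each connector has probability $d^{-\ell}$. The output has weight at least $z^{q\ell}$ times the product of the core weights. Summing over $\mathcal E$ proves the lemma. ∎

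*Proof of Lemma 2.3.* Write $\chi_M(z)$ for the truncated series. By (2.1), for $M>n$,
$$\chi_M(z)\le\chi_n(z)+\chi_M(z)^3/n.$$
Suppose $\chi_n<\sqrt n/12$. For $0\le z\le(1+1/n)z_c$ we then have $\chi_n(z)<\sqrt n/4$, so $\chi_M(z)\ne\sqrt n/2$. By continuity from $z=0$, we get $\chi_M(z)<\sqrt n/2$ for all $M$. This contradicts the definition of $z_c$.

For the upper bound, join two elements of $\mathcal P_n$ by a connector of length $\ell=\lceil C\log n\rceil$. By Lemma 2.1(2), they touch with probability at most $1/2$. Lemma 2.2 with $D=3n$ gives $\chi_{2n+\ell}\ge\chi_n^2n^{-C'}$ for large $n$.

So $\chi_n/(3n)^{C'}$ is at least squared under $n\mapsto2n+\ell$, while the $i$th iterate of $n$ is $O(2^i)$. If this ratio ever exceeded $1$, then $\chi_n$ would grow exponentially along a subsequence. That is impossible. ∎

*Proof of Lemma 6.3.* A terminal equal or adjacent to the base has boundedly many positions. By Menger's theorem, any other terminal lies on a cycle of $H$ through the base. So the base and these other terminals lie on a subgraph that is a point, a cycle, two cycles sharing one vertex, or a theta graph.

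Cut this subgraph into arcs at its terminals and branch points. Assign the remaining vertices of $H$ to the arcs along a spanning forest. This covers $H$ by boundedly many animals $H_i$ that overlap only at ends of arcs. Hence $|H|^{2/5}w(H)\le C\prod_i|H_i|^{2/5}w(H_i)$.

The sum is therefore bounded by expressions of the forms
$$F^{*a}(e),\qquad F^{*a}(e)F^{*b}(e),\qquad\sum_xF^{*a}(x)F^{*b}(x)F^{*c}(x).$$
All are finite, since $\|F\|<\infty$.

A further vertex of $H$ is joined to the subgraph by one more arc. The resulting bound is $f*F$ with $f\in\ell^1$, which has finite norm.

Finally, cutting a spanning tree at two points of its path from $e$ to $y$ gives $\operatorname{dist}(e,y)^2G(y)\le2G^{*3}(y)$. Letters with $x(s)=y$ and $\operatorname{dist}(e,y)\ge2$ have total weight at most $CG(y)^2$. The last claim follows from $\sum_yG(y)G^{*3}(y)<\infty$. ∎

*Proof of Lemma 6.4.* Fix a junction in a word and translate it to $e$. By Lemma 6.3 and (6.4), a letter $i$ places away occupies a set $X$ with $\|u_X\|\le C\theta^i$. Hence the whole word has bounded $\|u_X\|$.

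Moreover, given a radius $r$, we can choose $M$ so that with probability close to one the following hold. All letters more than $M$ places away, including their bases, avoid the ball of radius $r+1$. The nearer letters belong to a fixed finite set.

For part 1, join the two words by a connector of length $\ell$. By Lemma 2.1(1), for large $\ell$ they do not touch, with probability close to one. Choose $M$ for $r=\ell$. Let $u$ and $u'$ be the last and first $M$ letters, or the whole word if it is shorter.

The union of $u$, the connector and $u'$ is an animal, marked at the start of $u$ and the end of $u'$. Remove the first mark, keep the component containing the second, and restore the first mark. Let $r$ be the word of this pointed animal. The connector does not touch $\xi_1$ or $\xi_2$, so $\xi_1r\xi_2$ is admissible.

For part 2, the expected number of occupied vertices in a ball $B$ about any junction is at most $C|B|^{1/2}$. So for a large fixed radius $r$, with probability at least $3/4$, the ball contains an unoccupied vertex adjacent to an occupied one.

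Choose $M$ for this radius, and use the junction at position $n+M$. Add the vertex to the animal of the $2M$ surrounding letters, and let $u'$ be the resulting word. The new vertex touches no other letter, so the replacement is admissible. ∎
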